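# Symplectic foliations on all almost contact five-manifolds and on the seven-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every almost contact structure on a closed five-manifold is homotopic to a codimension-one symplectic foliation. We also construct a codimension-one symplectic foliation of $S^7$. Both proofs use open books and one model foliation of $S^1\times D^4$.

## 1. Introduction

Everything is $C^\infty$. A *symplectic foliation* is a codimension-one foliation with a leafwise closed, nondegenerate, leafwise 2-form. Equivalently, it is a regular Poisson structure of corank one. On an oriented manifold it determines an *almost contact structure*: a cooriented hyperplane field with a nondegenerate 2-form. The existence problem asks whether this is the only obstruction on a closed manifold. Dimension five is the first in which leafwise closedness is a real condition.

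**Previous results.**

- Mitsumatsu [Mi] made Lawson's foliation of $S^5$ symplectic. See [Mi2, KKMM] for further foliations of $S^5$.
- Mori [Mo] constructed symplectic foliations of $S^4\times S^1$. Other constructions are in [OT, GNT].
- The most general result I know is due to Gironella and Toussaint [GT]. They construct symplectic foliations on a large class of *simply connected* almost contact five-manifolds, including all those with $b_2\ge2$ and spin examples with $b_2\le 1$. Their theorem does not prescribe the homotopy class. In dimensions at least seven they solve the existence problem for the weaker notion of *conformal* symplectic foliation.

In [GT] the general existence problem is recorded as open, as is the case of the spheres $S^{2n+1}$, $n\ge3$.

**New results.**

**Theorem A.** *Every almost contact structure on a closed five-manifold is homotopic to the almost contact structure of a symplectic foliation.*

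There is no assumption on the fundamental group. An oriented five-manifold is almost contact exactly when $W_3=0$ [Ge, §8.1]. So a closed oriented five-manifold has a symplectic foliation if and only if it is spin$^c$.

**Theorem B.** *The standard sphere $S^7$ has a symplectic foliation.*

We do not settle the spheres of dimension nine and higher.

**Method.** Van Koert [vK] proves an existence theorem for contact five-manifolds by building them as open books. He uses book-connected sums, and Brieskorn pages whose defining equation is cut off near the boundary. We apply these tools to foliations.

The mapping torus of an open book is already symplectically foliated, so the difficulty lies at the binding. As in Etnyre's work on contact structures [Et], an open book of the binding reduces the problem to holes $S^1\times D^4$. Our main step, Proposition 4, fills these holes without changing the manifold. We repeatedly use the Thurston–Gompf device of adding a large multiple of an area form from the base of a fibration.

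We use the following published results.

1. Every almost contact structure on a closed five-manifold is homotopic to a contact structure [CPP, BEM].
2. Every closed contact manifold is obtained by the Thurston–Winkelnkemper–Giroux construction from an open book with Weinstein page and compactly supported symplectic monodromy. In dimension three, a supporting open book determines the contact structure up to isotopy [Gi, BHH]. The construction is recalled in [vK, §2].
3. The group of compactly supported diffeomorphisms of an open interval is perfect [Th, Ep].

Throughout, $S^1=\mathbb R/\mathbb Z$, and $\equiv$ denotes equality after restriction to leaves.

## 2. Filling $T^3\times D^2$

Let $T=\mathbb R^3/\mathbb Z^3$, with constant unit volume form $\mathrm{vol}$. Let $s$ be the coordinate on $S^1=\partial D^2$.

A **datum** is a pair of forms on $T\times S^1$,
$$\alpha=ds+\sum_{j=1}^m\chi_j(s)\,h_j,\qquad \Omega=\Omega_s .$$
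Here $I_1,\dots,I_m\subset S^1$ are the interiors of disjoint closed arcs, and $\chi_j$ has compact support in $I_j$. The *labels* $h_j$ are constant integral 1-forms on $T$, and $\Omega_s$ is a loop of constant 2-forms on $T$. We require that for some primitive integral constant 1-form $w$:

- **(D1)** $w\wedge\Omega_s=\mathrm{vol}$ for all $s$;
- **(D2)** on $I_j$ we have $\Omega_s=\Omega^j+c_j(s)\,h_j\wedge w$, with $\Omega^j$ constant and $c_j$ smooth on $\overline{I_j}$.

The form $\alpha$ is integrable, and (D2) gives $\alpha\wedge d\Omega=0$. On $\mathbb R\times T\times S^1$ we have
$$\alpha\wedge(\Omega+dt\wedge w)^2=2\,ds\wedge dt\wedge\mathrm{vol}.$$
So $(\alpha,\Omega+dt\wedge w)$ is a symplectic foliation. Call the datum **fillable** if $T\times D^2$ has a symplectic foliation of this form on a collar of its boundary, with $t$ increasing inwards.

In this definition we may replace $w$ by any constant form $v$ with $v\wedge\Omega_s>0$ for all $s$. Indeed, we can insert a collar with the form $\Omega+dt\wedge v_t$, where $v_t$ moves along the segment from $v$ to $w$.

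**Proposition 1.** *Every datum is fillable.*

We need two lemmas. In both, $S$ is a compact connected oriented surface with boundary circles $\partial_0,\dots,\partial_r$, where $r\ge1$. Each circle has positively oriented collar coordinates $(t,a)$, $a\in S^1$. The coordinate $t$ increases inwards at $\partial_0$ and outwards at the other circles.

**Lemma 2.** *Let $J$ be a circle or a compact interval. Let $\mathcal G$ be a foliation of $S\times J$ that is transverse to the $J$-fibres, tangent to $S\times\partial J$, and pulled back from $\partial S\times J$ on the collars.*

*(a) The pullback to a collar of any leafwise 1-form on $\partial_0\times J$ extends to a leafwise closed form $b$ on $S\times J$.*

*(b) Near $\partial_i\times J$, $i\geq 1$, we may change $b$ to the pullback of any form leafwise cohomologous to $b|_{\partial_i\times J}$.*

*Proof.* The given form is leafwise closed, since the boundary leaves are one-dimensional. As $r\ge1$, the surface is obtained from a collar of $\partial_0$ by attaching bands. Over a band the foliation is a product. Near the two ends of the band the form is the leafwise differential of a function. Extending this function over the band proves (a).

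For (b), the two forms differ on a collar by the leafwise differential of a function. Cut this function off. ∎

The next lemma is an open book construction. Fix integral coordinates $(x,y,a)$ on $T$ with $\mathrm{vol}=dx\wedge dy\wedge da$. They identify each $T^2\times\partial_i$ with $T$.

**Lemma 3.** *Suppose $T^2\times S\times S^1$ carries a foliation transverse to $\partial_s$ and a leafwise closed 2-form. Represent the latter by a family $\widehat\Omega_s$ of forms on $T^2\times S$. Assume:*

1. *near $T^2\times\partial_i\times S^1$, the foliation and form are pulled back from a datum $\mathcal D_i$;*
2. *for $s$ in some open arc, the foliation is $\ker ds$;*
3. *$\widehat\Omega_s(\partial_x,\partial_y)>0$ everywhere.*

*If $\mathcal D_1,\dots,\mathcal D_r$ are fillable, then so is $\mathcal D_0$.*

*Proof.* Start with the open book of $S^1\times S^2$ with annular page and trivial monodromy. Call one binding circle $\partial_0$. Away from $\partial_0$, take book-connected sums with the Hopf link and trefoil open books of $S^3$ until the page is $S$. This does not change the manifold. Let $\mu$ be the resulting monodromy, the identity near $\partial S$. The mapping torus $S_\mu$, together with the solid tori $\partial_i\times D^2$ for $i\ge1$, is then $S^1\times D^2$. Its meridian is the $s$-circle over $\partial_0$.

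Choose an area form $\sigma$ on $S$ equal to $dt\wedge da$ on the collars. Cut at a value of $s$ in the arc of (2), and reglue by $\mathrm{id}\times\mu$. Within this arc, interpolate linearly between $\widehat\Omega_s,\sigma$ and their pullbacks so that they match across the cut. The resulting forms $\widehat\Omega_s,\sigma_s$ are leafwise closed and unchanged near the boundary. Condition (3) persists, and each $\sigma_s$ is an area form on $S$. Therefore
$$(\widehat\Omega_s+C\sigma_s)^2=\widehat\Omega_s^2+2C\,\widehat\Omega_s\wedge\sigma_s>0$$
for large $C$. After rescaling $t$, glue in the fillings of $\mathcal D_1,\dots,\mathcal D_r$, using $v=da$. The result is a filling of $\mathcal D_0$ on $T^2\times S^1\times D^2$. ∎

*Proof of Proposition 1.* We induct on the number $m$ of labels. When $S$ is a pair of pants, $\gamma$ denotes a closed 1-form equal to $0$, $da$, $-da$ near $\partial_0,\partial_1,\partial_2$ respectively.

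**Step 0: no labels.** Choose coordinates with $w=da$. Then
$$\Omega_s=dx\wedge dy+u_1(s)\,da\wedge dx+u_2(s)\,da\wedge dy .$$
Let $S$ be a pair of pants. The solid torus $N=S^1\times D^2$ is the union of $S\times S^1$ and two solid tori, with $\partial N=\partial_0\times S^1$. Foliate $S\times S^1$ by $\ker(ds+\sqrt2\,\gamma)$. Extend this foliation over the two solid tori in the usual way, by spiralling onto Reeb components in their interiors.

By Lemma 2(a), each $u_i(s)\,da$ extends to a leafwise closed form $b_i$ on $S\times S^1$. On the two inner boundary tori the foliation is linear with Diophantine slope. Fourier series show that $b_i$ is leafwise cohomologous there to a constant multiple of $da$.

Each inner solid torus has a closed 1-form which is constant, integral and nonzero near its boundary. The slope is irrational, so this form is leafwise a nonzero multiple of $da$ there. By Lemma 2(b), $b_i$ therefore extends over $N$.

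Let $\sigma$ be a leafwise area form on $N$ equal to $dt\wedge da$ near $\partial N$. The form
$$dx\wedge dy+b_1\wedge dx+b_2\wedge dy+C\sigma$$
on $T^2\times N$ is leafwise closed. Its square is $2\,dx\wedge dy\wedge(C\sigma-b_1\wedge b_2)$. For large $C$ it gives a filling.

**Step 1: reduction to the case where $h_1\wedge\Omega_s$ never vanishes.** Let $m\geq1$. Again take $w=da$ and let $S$ be a pair of pants. Choose $p:S\to S^1$ equal to $a$ near $\partial_0$ and $\partial_1$, and constant near $\partial_2$. Put $\Pi=\mathrm{id}\times p:T^2\times S\to T$. Extend $c_1$ to $S^1$ so that it vanishes on the other arcs $I_j$. For a large integer $k$, set
$$\widehat\alpha=\Pi^*\alpha+k\chi_1(s)\gamma,\qquad
\widehat\Omega=\Pi^*\Omega+k\,c_1(s)\,\gamma\wedge p^*da .$$

Let $H=\Pi^*h_1+k\gamma$, a closed form. Over $I_1$ we have
$$\widehat\alpha=ds+\chi_1H,\qquad \widehat\Omega=\Pi^*\Omega^1+c_1H\wedge p^*da .$$
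Thus $\widehat\alpha$ is integrable and $\widehat\alpha\wedge d\widehat\Omega=0$ there. Over the other arcs both forms are pullbacks. Outside the arcs, $\widehat\alpha=ds$ and $\widehat\Omega_s$ is closed.

The hypotheses (1)–(3) of Lemma 3 hold, with these boundary data:

- $\mathcal D_0$ is the given datum.
- $\mathcal D_1$ is the given datum with $h_1$ replaced by $h_1+kw$.
- $\mathcal D_2$ has $\Omega=dx\wedge dy$ and labels $\bar h_1-kw,\bar h_2,\dots,\bar h_m$. The bar deletes the $da$-component.

Both new data satisfy (D1) and (D2) and have $m$ labels. For large $k$, the wedge product of their first label with their $\Omega_s$ never vanishes. It suffices to fill such data.

**Step 2: erasing the first label.** Suppose $h_1\wedge\Omega_s$ never vanishes. Choose *new* integral coordinates $(x,y,a)$ in which $h_1=l\,da$, with $l\neq0$ and $da\wedge\Omega_s>0$. The form $w$ is unchanged and need not equal $da$.

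Over $I_1$ the foliation is now pulled back from the annulus with coordinates $(a,s)$. On that annulus it is the suspension of a compactly supported diffeomorphism of $I_1$. This diffeomorphism is a product of $g$ commutators, for some $g$.

Let $S$ have genus $g$ and two boundary circles. The commutator expression defines a foliation $\mathcal G$ of $S\times \overline{I_1}$, transverse to $\partial_s$. It is the given suspension near $\partial_0$, and it is $\ker ds$ near $\partial_1$ and near the ends of $I_1$. Here the underlying interval bundle is trivial relative to the boundary, because the group of compactly supported diffeomorphisms of an interval is convex.

By Lemma 2, $l\,c_1(s)\,da$ extends from $\partial_0$ to a leafwise closed form $b$. Averaging in $a$, we may assume $b=l\,\tilde c(s)\,da$ near $\partial_1$. Choose $p:S\to S^1$ equal to $a$ near both boundary circles, and put $\Pi=\mathrm{id}\times p$. Near the ends of $I_1$ the leaves are level sets of $s$. A cutoff in $s$ therefore lets us also assume $b=l\,c_1(s)\,p^*da$ near these ends.

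Over $I_1$, give $T^2\times S\times S^1$ the pullback of $\mathcal G$ and the leafwise closed form
$$\widehat\Omega=\Pi^*\Omega^1+b\wedge\Pi^*w .$$
Elsewhere use $\Pi^*\alpha$ and $\Pi^*\Omega$. These definitions agree near the ends of $I_1$, and $\widehat\Omega_s(\partial_x,\partial_y)=\Omega_s(\partial_x,\partial_y)>0$.

At $\partial_0$ we have the given datum. At $\partial_1$ the first label has disappeared, and on $I_1$ the 2-form is $\Omega^1+\tilde c(s)\,h_1\wedge w$. So (D1) holds with the same $w$, and (D2) holds on the remaining arcs. This datum is fillable by induction. Lemma 3 completes the proof. ∎

## 3. A foliation of $S^1\times D^4$

We construct a symplectic foliation of $S^5$ that is a product near an unknotted $S^3$.

On $S^5\subset\mathbb C^3$ write $z_j=\sqrt{x_j}\,e^{2\pi i\varphi_j}$. The point $(x_1,x_2,x_3)$ lies in the standard triangle $\Delta$. Away from the centre of $\Delta$, put
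$$s=\frac1{2\pi}\arg\sum_{j=1}^3x_je^{2\pi ij/3}\in S^1,\qquad t=x_1x_2x_3 .$$
The $j$-th vertex has $s=j/3$. The sphere $S^3=\{z_3=0\}$ lies over the edge where $1/3\le s\le2/3$.

The level sets of $s$ are the rays from the centre. Since $\log t$ is strictly concave, $t$ has negative derivative along these rays in the interior of $\Delta$. The same holds at interior points of the edges. Checking the sign on the edge $x_3=0$ gives
$$ds\wedge dt=G\,dx_2\wedge dx_3,\qquad G>0\text{ except at the vertices, where }G=0. \tag{1}$$

For $j=1,2,3$, let $I_j=\{|s-j/3|<1/10\}$ and $h_j=d\varphi_j$. Choose $\chi_j\le0$ with compact support in $I_j$ and equal to $-1$ for $|s-j/3|\le1/20$.

For use in Theorem B, choose eight more arcs $I_4,\dots,I_{11}\subset(1/3,2/3)$, so that all eleven closures are disjoint. Give them the labels $h_j=d\varphi_1$ and nonzero functions $\chi_j\le0$. Set
$$\alpha=ds+\sum_{j=1}^{11}\chi_j(s)h_j\qquad\text{on }U=\{t\le1/54\}\subset S^5 .$$
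Each $h_j$ is smooth where $s\in I_j$. The form $ds$ vanishes only on the three circles over the vertices, and there $\alpha=-d\varphi_j$. So $\alpha$ defines a foliation of $U$. Its restriction $\alpha_0$ to $S^3$ is also nowhere zero. Put $\mathcal F=\ker\alpha_0$.

**Proposition 4.** *There is a leafwise area form $\sigma$ for $\mathcal F$, invariant under the rotations of $z_1$ and $z_2$, with the following property. For every $C\ne0$, the manifold $S^1\times D^4$ has a symplectic foliation which, on a collar $[0,\varepsilon)\times S^1\times S^3$, is the pullback of $\mathcal F$ with the form*
$$dr\wedge da+C\sigma .$$
*Here $a$ is the coordinate on $S^1$, and $r$ increases inwards.*

*Proof.* **A datum.** Choose $\kappa:\mathbb R\to[0,1]$ with $\kappa(e)=0$ for $e\le-1/40$ and $\kappa(e)+\kappa(-e)=1$. Put $e=s-1/3$. For $|e|\le1/6$, define
$$\Omega_s=\kappa(e)\,d\varphi_1\wedge d\varphi_2+(1-\kappa(e))\,d\varphi_3\wedge d\varphi_1 .$$
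Extend this to all $s$ by cyclic symmetry. Let $w=d\varphi_1+d\varphi_2+d\varphi_3$ and $\mathrm{vol}=d\varphi_1\wedge d\varphi_2\wedge d\varphi_3$. Then $w\wedge\Omega_s=\mathrm{vol}$. On $I_1$ we have
$$\Omega_s=d\varphi_3\wedge d\varphi_1+\kappa\,h_1\wedge w,$$
and similarly on $I_2$ and $I_3$. On the other arcs $\Omega_s$ is constant. So $(\alpha,\Omega)$ is a datum.

**Extension across $t=0$.** Let $m(e)=\int_{-\infty}^e\kappa$. Then $m=0$ for $e\le-1/40$, and $m=e$ for $e\ge1/40$. For $|e|<1/20$ we have $d\varphi_1\equiv de$, and hence
$$\Omega\equiv dm\wedge d\varphi_2+d(m-e)\wedge d\varphi_3 .$$
On this sector of $\Delta$, write $e=q\,(x_2-x_3)$ with $q$ smooth and positive. Choose a cutoff $\vartheta$ on $\Delta$, supported in $\{|e|<1/20,\ t<1/54\}$ and equal to $1$ near $\{|e|\le1/40,\ t=0\}$. Put
$$n_1=\vartheta\,(qx_2-m).$$
Define $n_2,n_3$ by cyclic symmetry, and let $n=n_1+n_2+n_3$. For a constant $C_0$, set
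$$\omega=\Omega+d(n+C_0t)\wedge w\qquad\text{on }U\cap\{t>0\}.$$

This form is leafwise closed. We claim that, as a leafwise form, it extends smoothly to $U$. The forms $x_j\,d\varphi_j$ are smooth, so $tw$ is smooth. Where $\vartheta=1$, we have
$$\Omega+dn\wedge w\equiv dn\wedge d\varphi_1+d(qx_2\,d\varphi_2)+d(qx_3\,d\varphi_3),$$
which is smooth. Up to symmetry, the remaining points of $\{t=0\}$ have $x_3=0$ and $1/3+1/40<s<2/3-1/40$. Near them $\Omega=d\varphi_1\wedge d\varphi_2$, and $n$ is divisible by $x_3$, so $nw$ is smooth. This proves the claim.

**Nondegeneracy.** We have
$$\alpha\wedge\omega^2=2\,ds\wedge d(n+C_0t)\wedge\mathrm{vol},$$
and $dx_2\wedge dx_3\wedge\mathrm{vol}$ extends to a volume form on $S^5$. At the first vertex,
$$ds=q(dx_2-dx_3),\qquad dn=q\,dx_2-\kappa(0)\,ds .$$
So $ds\wedge dn=q^2\,dx_2\wedge dx_3$ there, and the same sign holds at the other vertices. By (1) and compactness, $\omega$ is leafwise nondegenerate on $U$ for large $C_0$.

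The rest of $S^5$ is $\{t\ge1/54\}=T\times D^2$. Near its boundary, $\omega=\Omega+C_0\,dt\wedge w$. Proposition 1 extends our symplectic foliation over $S^5$.

**A product neighbourhood of $S^3$.** On $U$ the structure is $T$-invariant. Invariance under rotation of $z_3$ implies that, along $S^3$, the $z_3$-planes are tangent to the leaves and $\omega$-orthogonal to $T\mathcal F$. Hence $\sigma=\omega|_{T\mathcal F}$ is a leafwise area form.

Trivialize these normal planes symplectically and apply a leafwise exponential map. We obtain a tubular neighbourhood $D^2\times S^3$ on which the foliation is the pullback of $\mathcal F$. The forms $\omega$ and $\omega_{D^2}+\sigma$ agree along $0\times S^3$. The radial homotopy operator writes their difference as the leafwise differential of a 1-form vanishing along $0\times S^3$. Moser's argument, whose vector field is tangent to the leaves, makes the forms agree on a smaller neighbourhood.

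Remove a small such neighbourhood. Its complement is $S^1\times D^4$ with the standard boundary identification, by uniqueness of tubular neighbourhoods and $\pi_3(SO(2))=0$. This proves the case $C=1$. In general, multiply the leafwise form by $C$, rescale $r$, and reverse $a$ if $C<0$. ∎

## 4. Proof of Theorem A

We may assume that $M$ is connected. By results (1) and (2) of the introduction, the given homotopy class contains a contact structure $\xi$ coming from an open book
$$M=P_\phi\cup(K\times D^2),\qquad K=\partial P .$$
Here $P$ is a four-dimensional Weinstein domain, so $K$ is connected, and $P_\phi$ is the mapping torus of the symplectic monodromy. We denote the fibration $P_\phi\to S^1$ by $\varphi_1$.

**Normalizing $\mathcal F$.** Put $\rho=|z_2|^2$ on $S^3$. Near $\rho=0$ we have $\alpha_0=d(s-\varphi_1)$. Shift $\varphi_1$ by a function of $\rho$, reparametrize $\rho$, and change the sign of $\sigma$ if necessary. We may then assume, for some $\rho_0>0$,
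$$-\alpha_0=d\varphi_1,\qquad\sigma=d\rho\wedge d\varphi_2\qquad\text{near }\{\rho\le\rho_0\}. \tag{2}$$
These coordinate changes are isotopic to the identity, so Proposition 4 still holds. They commute with rotations. Since all $\chi_j\le0$, we still have
$$-\alpha_0(R)\ge0,\qquad R=\partial_{\varphi_1}+\partial_{\varphi_2}. \tag{3}$$

**A collar with corners for $P$.** Choose an open book $(\Sigma,h)$ supporting the contact structure of $K$, with mapping torus $\varphi_2:\Sigma_h\to S^1$. Choose a collar $A$ of $\partial\Sigma$ and a point $p\notin A$, with $h$ equal to the identity near both. Choose a 1-form $\lambda_\Sigma$ with $d\lambda_\Sigma>0$ that vanishes at $p$ and equals $r\,da$ on $A$. Here $r>0$ increases outwards.

As in [TW], interpolation between $\lambda_\Sigma$ and $h^*\lambda_\Sigma$ gives a form $\lambda_0$ on $\Sigma_h$ with $d\lambda_0$ positive on the fibres. It equals $\lambda_\Sigma$ over $A$ and near $p$. Consider
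$$Q=\big(\Sigma_h\times(0,\rho_0]\big)\cup\big(A\times\{z_2:|z_2|^2\le\rho_0\}\big),\qquad \Lambda=\lambda_0+C\rho\,d\varphi_2 ,$$
where the pieces are glued by $z_2=\sqrt\rho\,e^{2\pi i\varphi_2}$ and $C>0$. The form $d\Lambda$ is symplectic.

For large $C$, the Liouville field points outwards along both faces $\Sigma_h\times\{\rho_0\}$ and $\partial\Sigma\times D^2$. On a smoothing of their union, $\Lambda$ is a Thurston–Winkelnkemper contact form for $(\Sigma,h)$. This smoothing is therefore contactomorphic to $K$.

Rescale the Liouville form of $P$, attach a piece of symplectization to match the contact forms, and attach the part of $Q$ outside the smoothing. This only adds a collar to $P$ and does not change $\xi$ up to isotopy. So we may assume that $P$ agrees with $(Q,\Lambda)$ near its boundary
$$K=\Sigma_h\cup(\partial\Sigma\times D^2).$$

**The foliation.** We now have
$$M=M_0\cup(\partial\Sigma\times D^4),\qquad M_0=P_\phi\cup(\Sigma_h\times D^2).$$
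Foliate $P_\phi$ by its symplectic pages.

Identify the solid torus $\{\rho\ge\rho_0\}\subset S^3$ with $S^1\times D^2$, where the circle coordinate is $\varphi_2$ and the disc has angular coordinate $\varphi_1$. Then $\Sigma_h\times D^2$ is a $\Sigma$-bundle over this solid torus. Give it the pullback of $\mathcal F$ and the leafwise closed form $d\lambda_0+C\sigma$. The square of this form is $2C\,d\lambda_0\wedge\sigma\ne0$.

By (2), the two structures glue smoothly on $M_0$. On the collar $A\times S^3$ of $\partial M_0$, the foliation is the pullback of $\mathcal F$ and the form is $dr\wedge da+C\sigma$. Proposition 4 extends them over each component of $\partial\Sigma\times D^4$. This gives a symplectic foliation of $M$, which we coorient by $d\varphi_1$ on $P_\phi$.

**The homotopy class.** Almost contact structures on the oriented manifold $M$ are, up to homotopy, sections of a bundle with fibre $SO(5)/U(2)\cong\mathbb{CP}^3$. This fibre has $\pi_3=\pi_4=\pi_5=0$.

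Let $D\subset K\times D^2$ be the disc over the point $(p,\varphi_2=0)\in\Sigma_h$. Since $K$ is connected, $M$ is obtained from $P_\phi\cup D$ by attaching cells of dimensions $3$, $4$ and $5$. It therefore suffices to construct the homotopy over $P_\phi\cup D$.

Let $\eta$ be the contact form of the open book construction. On $P_\phi$ its Reeb field is positively transverse to the pages, and $d\eta$ restricts to their symplectic form. Interpolate linearly from $\eta$ to $d\varphi_1$, keeping the 2-form $d\eta$. This gives the homotopy on $P_\phi$.

Near $D$ we have $\eta=H_1\Lambda|_K+H_2\,d\varphi_1$, for radial functions $H_1>0$ and $H_2\ge0$. Along $D$ there is a splitting $TM=T_p\Sigma\oplus TS^3$. Because $\lambda_\Sigma(p)=0$, each of our two structures is the symplectic direct sum of $T_p\Sigma$ and a cooriented plane in $TS^3$. The two planes are defined by
$$C\rho_0H_1\,d\varphi_2+H_2\,d\varphi_1\qquad\text{and}\qquad-\alpha_0 .$$
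The first covector is positive on $R$. The second is nonzero and, by (3), nonnegative on $R$. Their linear interpolation therefore never vanishes. On $\partial D$ it is the interpolation already chosen. The area forms on the two oriented summands are a contractible choice, so the homotopy extends over $D$. ∎

## 5. Proof of Theorem B

We decompose $S^7$ into a Lefschetz-type fibration over $S^3$, with Brieskorn fibre, and a torus bundle over $S^1\times D^4$. Homology and cohomology have real coefficients.

### 5.1 The decomposition

Let $f(z)=z_1^3+z_2^3+z_3^3$, and now let $K=f^{-1}(0)\cap S^5$. Choose a cutoff $\psi(|z|)$ equal to $1$ for $|z|\le1/3$ and to $0$ for $|z|\ge2/3$. Take a small $\delta>0$, and then a much smaller generic linear form $\ell$. The function $f+\ell$ has eight nondegenerate critical points, all in $|z|<1/3$. Its critical values $v_1,\dots,v_8$ are distinct and satisfy $|v_j|<\delta$.

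Cutting off the equation as in [vK, §4.1.1], put
$$Y=\{(z,u)\in\mathbb C^3\times\mathbb C^2:\ |z|\le1,\ |u|\le\delta,\ f(z)=\psi(|z|)(u_1-\ell(z))\}.$$
Then
$$\partial Y=E\cup(K\times D^4),\qquad E=Y\cap\{|u|=\delta\}.$$

Deform $\psi$ linearly to $1$ and $\ell$ to $0$. All transversality conditions persist. For $|z|\le1/3$ the set is a graph, and the critical values stay inside $|u_1|<\delta$. For $|z|\ge1/3$ the equation is a small perturbation of $f=0$. So $Y$ is diffeomorphic to
$$\{(z,u_2)\in\mathbb C^4:\ |z|\le1,\ |f(z)|^2+|u_2|^2\le\delta^2\}.$$
Both faces of this domain are transverse to the radial field. After rounding corners, $\partial Y$ is therefore the standard $S^7$.

The map $\pi:E\to S^3$, $(z,u)\mapsto u$, is a product near $\partial E=K\times S^3$. Its critical values form the unlink with components $L_j=\{u_1=v_j\}$. Off this link it is a bundle whose fibre is the Milnor fibre $P$ of $f$. The monodromy around a meridian of $L_j$ is a Dehn twist in a vanishing sphere, of self-intersection $-2$.

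Let $\Theta$ be the pullback to $E$ of the standard symplectic form of $\mathbb C^3$. It is symplectic on the regular part of every fibre. Indeed, the fibres are complex for $|z|\le1/3$ and are $C^1$-close to the cone $f=0$ elsewhere. Near $\partial E$ we have $\Theta=d(r\lambda)$, where $r=|z|^2$ and $\lambda$ is the standard contact form of $K$.

The manifold $K$ is a circle bundle over the Fermat cubic curve, a two-torus, and $d\lambda$ is the pullback of an area form. By Moser's theorem there are coordinates $a,a'\in S^1$ on this torus with $d\lambda=c\,da\wedge da'$ for a constant $c>0$. The form $\beta_K=da'\wedge\lambda$ is closed, and
$$da\wedge\beta_K=c^{-1}\lambda\wedge d\lambda,\qquad \lambda\wedge\beta_K=0,\qquad da\wedge d\lambda=0. \tag{4}$$

### 5.2 Positioning the unlink

Return to the foliation $\mathcal F$ of Section 3. For $j=1,\dots,8$, choose a $\varphi_1$-circle in $S^3$ on which $\chi_{j+3}\ne0$. These circles are transverse to $\mathcal F$ and form an unlink. Choose thin tubular neighbourhoods $N_j\subset\{s\in I_{j+3}\}$ foliated by meridian discs. They lie in pairwise disjoint balls $B_j$.

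Inside $N_j$ take the $(2,1)$-cable of the core. It is an unknot transverse to $\mathcal F$, and it **winds twice** around $N_j$. The eight cables again form an unlink.

After moving $(\mathcal F,\sigma)$, $s$, $N_j$ and $B_j$ by an isotopy of $S^3$, we may assume that these cables are the $L_j$. The components of an unlink can be matched with any orientations. So we may also assume that near $L_j$ the leaves are the discs $\arg u_2=\text{const}$, and that $\sigma$ is positive for their complex orientation. Proposition 4 is unaffected by the isotopy.

The map $\pi$ is transverse to $\mathcal F$, so $\pi^*\mathcal F$ is a foliation of $E$. Near the critical points its leaves are open subsets of $\mathbb C^3$, on which $\pi$ is the holomorphic function $f+\ell$. There $\Theta+C\pi^*\sigma$ is Kähler for every $C\ge0$. Elsewhere $\Theta^2\wedge\pi^*\sigma$ is a leafwise volume form. By compactness, $\Theta+C\pi^*\sigma$ is leafwise symplectic on $E$ for large $C$. Fix such a $C$.

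**Lemma 5.** *There is a leafwise closed 2-form $\beta$ on $E$ equal to $\beta_K$ near $\partial E$.*

*Proof.* The fibre $P$ is homotopy equivalent to a wedge of 2-spheres. By duality,
$$H^q(P,K)=0\qquad\text{for }q=0,1,3. \tag{5}$$
Let $\mathcal A$ be the set of closed 2-forms on $P$ equal to $\beta_K$ near $K$, modulo differentials of 1-forms vanishing near $K$. By (5), it is a nonempty affine space over $H^2(P,K)$.

By the Picard–Lefschetz formula, the Dehn twist in a vanishing sphere $V$ acts on $\mathcal A$ by
$$b\longmapsto b+\langle b,V\rangle\,\mathrm{PD}(V).$$
Since $V\cdot V=-2$, this is an involution.

We have $\pi_1(B_j\setminus L_j)=\mathbb Z$, and a meridian of $N_j$ represents twice a generator. It therefore acts trivially on $\mathcal A$. These meridians normally generate $\pi_1(S^3\setminus\bigcup_jN_j)$, so that whole group acts trivially.

Put
$$W_i=S^3\setminus\bigcup_{j\ne i}\operatorname{int}N_j .$$
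By van Kampen's theorem, $\pi_1(W_i\setminus L_i)$ is generated by the preceding group and $\pi_1(N_i\setminus L_i)$. The latter acts through $\pi_1(B_i\setminus L_i)$. Thus $\pi_1(W_i\setminus L_i)$ acts on $\mathcal A$ through a single involution, and has a fixed point $b_i$.

We extend $b_i$ to a closed form $\beta_i$ on $\pi^{-1}(W_i)$, equal to $\beta_K$ near $\partial E$. First take a handle decomposition, with one 0-handle, of the complement in $W_i$ of a thin neighbourhood of $L_i$. The obstruction to extending over the preimage of a $k$-handle lies in $H^{3-k}(P,K)$. For $k=1$ it is the difference between $b_i$ and its image under monodromy, which is zero. For $k=2,3$ it vanishes by (5).

The neighbourhood of $L_i$ consists of one 2-handle and one 3-handle. Let $X$ be the six-dimensional preimage of a meridian disc. The two remaining obstructions lie in
$$H^3(X,\partial X)\cong H_3(X)\qquad\text{and}\qquad H^2(X,\partial X)\cong H_4(X).$$
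Up to homotopy, $X$ is $P$ with a 3-cell attached along a vanishing sphere. That sphere is nonzero in $H_2(P)$, since its square is $-2$. Both groups therefore vanish, and $\beta_i$ exists.

Finally, choose nonnegative functions $\theta_1(s),\dots,\theta_8(s)$ on $S^3$ with sum $1$. Choose them constant near each $\overline{I_j}$, with $\theta_i=1$ on $I_{i+3}$. Then $\theta_i$ is supported in the interior of $W_i$. It varies only where $\mathcal F=\ker ds$, so $d\theta_i\equiv0$. The form
$$\beta=\sum_i(\theta_i\circ\pi)\,\beta_i$$
has the required properties. ∎

### 5.3 Closing up

For small $\varepsilon>0$, the form $\Theta+\varepsilon\beta+C\pi^*\sigma$ is leafwise symplectic on $E$. We modify its end by Mitsumatsu's method [Mi]. On $[1,3]\times K$, put
$$\omega_{\rm end}=d(k(r)\lambda)+\varepsilon\beta_K+l(r)\,dr\wedge da .$$
Here $k=r$ near $1$, $k'>0$ on $[1,2)$, and $k$ is constant on $[2,3]$. The function $l\ge0$ vanishes near $1$ and equals $1$ on $[3/2,3]$. This form is closed, and (4) gives
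$$\omega_{\rm end}^2=2\,(kk'+\varepsilon l/c)\,dr\wedge\lambda\wedge d\lambda>0 .$$

Attach the collar $[1,3]\times K\times S^3$ to $E$, with the pullback of $\mathcal F$ and the form $\omega_{\rm end}+C\sigma$. Near the new boundary this form is
$$\Omega_K+dr\wedge da+C\sigma,\qquad\Omega_K=k(3)\,d\lambda+\varepsilon\beta_K. \tag{6}$$

Let $\omega_0$ be the leafwise form on $S^1\times D^4$ from Proposition 4. Pull back that foliation by the torus bundle
$$a\times\mathrm{id}:K\times D^4\to S^1\times D^4,$$
and give it the leafwise closed form $\Omega_K+\omega_0$. By (4), $\Omega_K$ is an area form on the torus fibres. Also $\Omega_K^2=0$. Hence, on leaves,
$$(\Omega_K+\omega_0)^3=3\,\Omega_K\wedge\omega_0^2\ne0 .$$
This structure agrees with (6) at the boundary. Gluing gives a symplectic foliation of $E\cup(K\times D^4)=S^7$. ∎

## References

[BEM] M. S. Borman, Y. Eliashberg, E. Murphy, *Existence and classification of overtwisted contact structures in all dimensions*, Acta Math. 215 (2015).

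[BHH] J. Breen, K. Honda, Y. Huang, *The Giroux correspondence in arbitrary dimensions*, arXiv:2307.02317.

[CPP] R. Casals, D. Pancholi, F. Presas, *Almost contact 5-manifolds are contact*, Ann. of Math. 182 (2015).

[Ep] D. B. A. Epstein, *Commutators of $C^\infty$-diffeomorphisms*, Comment. Math. Helv. 59 (1984).

[Et] J. Etnyre, *Contact structures on 5-manifolds*, arXiv:1210.5208.

[Ge] H. Geiges, *An Introduction to Contact Topology*, Cambridge University Press, 2008.

[Gi] E. Giroux, *Géométrie de contact: de la dimension trois vers les dimensions supérieures*, Proc. ICM 2002, vol. II.

[GNT] F. Gironella, K. Niederkrüger, L. Toussaint, *Vanishing cycles of symplectic foliations*, arXiv:2410.07090.

[GT] F. Gironella, L. Toussaint, *Existence of conformal symplectic foliations on closed manifolds*, arXiv:2111.00550.

[KKMM] N. Kasuya, H. Kodama, Y. Mitsumatsu, A. Mori, *Lefschetz fibrations on the Milnor fibers of cusp and simple elliptic singularities*, arXiv:2111.00749.

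[Mi] Y. Mitsumatsu, *Leafwise symplectic structures on Lawson's foliation*, J. Symplectic Geom. 16 (2018).

[Mi2] Y. Mitsumatsu, *Modification of convex ends to cylindrical and symplectic foliations*, arXiv:2202.04556.

[Mo] A. Mori, *A note on Mitsumatsu's construction of a leafwise symplectic foliation*, arXiv:1202.0891.

[OT] B. Osorno Torres, *Codimension-one symplectic foliations: constructions and examples*, thesis, Utrecht, 2015.

[Th] W. Thurston, *Foliations and groups of diffeomorphisms*, Bull. Amer. Math. Soc. 80 (1974).

[TW] W. Thurston, H. Winkelnkemper, *On the existence of contact forms*, Proc. Amer. Math. Soc. 52 (1975).

[vK] O. van Koert, *Open books on contact five-manifolds*, arXiv preprint, February 2006.
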